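\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Fact}[equation]{Fact}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\bA}{\mathbb A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fM}{\mathfrak M}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\sY}{\mathsf Y}
\newcommand{\Ytw}{\mathsf Y^{\mathrm{tw}}}
\newcommand{\sB}{\mathsf B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
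\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\bU}{\mathbf U}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\ve}{\varepsilon}
\newcommand{\tD}{\widetilde\Delta}
\newcommand{\id}{\operatorname{id}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Stab}{\operatorname{Stab}}

\title[Spin modules and $\sigma$-quiver varieties]
{Spin modules, involutions on quiver varieties, and twisted Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the twisted Yangian acts on the equivariant cohomology of every smooth $\sigma$-quiver variety of type ADE, after tensoring with a finite dimensional spin module. No condition on the framing or on polarizations is needed. The spin module is one-dimensional exactly when Nakajima's compatibility condition on polarizations can be satisfied, and we decide in every type whether this happens. The result applies in particular to symplectic instantons on ALE spaces, for which the condition fails.
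\end{abstract}
\maketitle

\section{Introduction}

The Yangian $\sY$ of a simple Lie algebra $\fg$ of type ADE acts on the equivariant cohomology of quiver varieties. Varagnolo \cite{Va} proved this by checking relations. Maulik and Okounkov \cite{MO} later recovered the action from $R$-matrices defined by stable envelopes. Li \cite{Li} proposed a parallel construction for symmetric pairs. It uses \emph{$\sigma$-quiver varieties} $\fM^\sigma$, the fixed loci of a symplectic involution $\sigma$ on quiver varieties. The involution depends on a diagram automorphism $\sigma'$ with $\sigma'^2=\id$ and on a type $(+)$ or $(-)$. For $\sigma'=\id$ one obtains moduli spaces of $\mathrm{SO}$ and $\mathrm{Sp}$ instantons on ALE spaces.

Nakajima \cite{N} discovered that Li's $K$-matrices are well defined only if the polarizations, which fix the signs of stable envelopes, satisfy a compatibility condition \cite[Assumption~5.4]{N}. He verified it for cotangent bundles of isotropic flag varieties, and for $\mathrm{SO}$-instantons of types A, D, $\mathrm E_6$ with certain minuscule framings. In type A he obtained representations of the Olshanski and Molev--Ragoucy algebras \cite[Th.~6.21, 7.4]{N}. He showed that the condition fails for $\mathrm{Sp}$-instantons of type $\mathrm A_{\ell-1}$, $\ell\ge3$. He left two questions open: does the condition hold in the other cases, and what acts on the cohomology when it fails? We answer both.

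Let $\fk\subset\fg$ be the fixed subalgebra of the composite of $\sigma'$ and the Chevalley involution. Let $\Ytw\subset\sY$ be the twisted Yangian of $(\fg,\fk)$, recalled in \S\ref{sec:Y}. In \S\ref{subsec:coeff} we define a vector space $S$. It is one-dimensional except in the following cases, which we call \emph{spinorial}.
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc|cc}
&\multicolumn{5}{c|}{\sigma'=\id,\ \text{type }(-)}&\multicolumn{2}{c}{\sigma'\ne\id,\ \text{type }(+)}\\
\fg&\mathrm A_{\ell-1}\ (\ell\ge3)&\mathrm D_n&\mathrm E_6&\mathrm E_7&\mathrm E_8&\mathrm D_n&\mathrm E_6\\\hline
\dim S&2^{\lfloor(\ell-1)/2\rfloor}&2^{\lfloor(n-1)/2\rfloor}&8&8&16&2^{\lfloor(n-2)/2\rfloor}&2
\end{array}
\end{equation}
Here $n\ge4$. Write $F_i$ for the equivariant cohomology of the quiver varieties with a one-dimensional framing at the vertex $i$.

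\begin{Theorem}\label{thm:main}
Take any diagram of type ADE, any $\sigma'$, and either type. Let $W$ be any framing space with a form of this type. Let $\TT$ be the product of $\CC^\times_\hbar$ and a torus of isometries of $W$.

\textup{(1)} The twisted Yangian $\Ytw$ acts $H^*_\TT(\mathrm{pt})$-linearly on
\[
\cH(W)=H^*_\TT(\fM^\sigma(W))\otimes S .
\]

\textup{(2)} Let $U$ be a line at a vertex $i$, and let $U^\sigma$ be its dual line. The twisted stable envelope
\[
F_i[u]\otimes\cH(W)\longrightarrow\cH(W\oplus U\oplus U^\sigma)
\]
is a homomorphism of $\Ytw$-modules, and an isomorphism after localization. The resulting $K$-matrices satisfy the reflection equation with the $R$-matrices of $\sY$.
\end{Theorem}

\begin{Theorem}\label{thm:pol}
\textup{(1)} Polarizations satisfying \cite[Assumption~5.4]{N} exist for all framings if and only if we are not in a spinorial case.

\textup{(2)} In a spinorial case, $\fk$ acts on $S$ by a spin representation: for each vertex $j$ fixed by $\sigma'$, the generator $x_j^+-x_j^-\in\fk$ has square $-\frac14$, and generators at adjacent fixed vertices anticommute.
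\end{Theorem}

Thus the condition holds for $\mathrm{SO}$-instantons in all types, including $\mathrm E_7$ and $\mathrm E_8$. For $\sigma'\ne\id$ in types D and $\mathrm E_6$, it is the type $(-)$ that satisfies it.

The construction starts from stable envelopes normalized by the repelling directions, which involve no choice of signs. We multiply them by elements of a twisted group algebra of the lattice of dimension vectors. This restores the usual $R$-matrices. The noncommutativity that remains is controlled by the connected components of $\fM^\sigma$, and it produces $S$. We then define generators of $\Ytw$ by traces of the $K$-matrix. Their relations follow from the vanishing of the invariants in a Lie algebra homology group.

Let us mention related work. For cotangent bundles of isotropic flag varieties, actions by explicit correspondences were given by Dong--Ma \cite{DM} and Su--Yang \cite{SY}. The algebra $\Ytw$ is due to MacKay \cite{Mac} and Belliard--Regelskis \cite{BR}. By work of Lu and Huang--Lu \cite{Lu1,HL,Lu2} it is isomorphic to the twisted Yangian in the Drinfeld presentation, so Theorem~\ref{thm:main} is an analogue of Varagnolo's theorem for all quasi-split pairs of type ADE. Our twisted group algebra is the one familiar from \cite{FK}. The representations in Theorem~\ref{thm:pol}(2) are, for $\sigma'=\id$, the generalized spin representations of \cite{HKL}. Similar signs occur in Wenzl's duality for spin representations \cite{Wz}. We do not treat singular $\sigma$-quiver varieties or $K$-theory, and we do not give formulas for the Drinfeld generators.

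The paper is organized as follows. In \S\ref{sec:Y} we prove a criterion for a module to be a $\Ytw$-module. In \S\ref{sec:inv} we study connected components of $\sigma$-quiver varieties. In \S\ref{sec:stab} we define twisted stable envelopes and $K$-matrices. Theorems~\ref{thm:main} and \ref{thm:pol} are proved in \S\ref{sec:action} and \S\ref{sec:pol}. In \S\ref{sec:ex} we compute the $K$-matrix for $\mathrm{Sp}$-instantons of type A.

\subsection*{Convention}
We put $\Bbbk=\CC[\hbar]$. Tensor products of $\Bbbk$-modules are over $\Bbbk$. The Cartan matrix is $\mathbf C=(a_{ij})_{i,j\in I}$, the Chevalley generators are $x_i^\pm$, $h_i$, and roots have square length $2$. The involution $\star$ of $I$ is given by $-w_0$. Conventions for quiver varieties are those of \cite{N}, with $\zeta_\CC=0$ and a $\sigma'$-invariant $\sqrt{-1}\zeta_{\mathbb R}>0$.

\section{Twisted Yangian}\label{sec:Y}

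\subsection{Definition}
Let $\{x_r\}$ be an orthonormal basis of $\fg$, and $\Omega=\sum x_r\otimes x_r$. The Yangian $\sY$ \cite{Dr} is a $\Bbbk$-algebra generated by $x$ and $J(x)$ for $x\in\fg$. We have $[x,J(y)]=J([x,y])$, each $x$ is primitive, and
\[
\Delta J(x)=J(x)\otimes1+1\otimes J(x)+\tfrac\hbar2[x\otimes1,\Omega].
\]
The filtration with $\deg x=0$, $\deg J(x)=1$ has $\gr\sY=\Bbbk\otimes\bU(\fg[z])$. For a $\sY$-module $F$, the module $F[u]$ is obtained by letting $J(x)$ act as $J_u(x)=J(x)+ux$.

Let $\theta\ne\id$ be an involution of $\fg$, with eigenspaces $\fk$ and $\fp$. Take orthonormal bases $\{k_r\}$ and $\{p_s\}$ of them. Write $\Omega=\Omega_\fk+\Omega_\fp$ and $C_\fk=\sum k_r^2$. The \emph{twisted Yangian} $\Ytw$ is the subalgebra of $\sY$ generated by $\fk$ and
\[
\sB(y)=J(y)+\tfrac\hbar4[y,C_\fk]\qquad(y\in\fp).
\]
It is a left coideal, because
\begin{equation}\label{eq:coideal}
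\Delta\sB(y)=\sB(y)\otimes1+1\otimes\sB(y)+\hbar[y\otimes1,\Omega_\fk].
\end{equation}

\subsection{A criterion for modules}
Let $\cF$ be the $\Bbbk$-algebra generated by $\bU(\fk)$ and symbols $\sB(y)$, linear in $y\in\fp$, subject only to $[x,\sB(y)]=\sB([x,y])$ for $x\in\fk$. Let $\cI$ be the kernel of the natural map $\phi\colon\cF\to\sY$. Formula \eqref{eq:coideal} defines a homomorphism $\tD\colon\cF\to\sY\otimes\cF$ with $(1\otimes\phi)\tD=\Delta\phi$. In the rest of this section we extend scalars to $\CC(\hbar)$.

Filter $\cF$ by the number of factors $\sB$. By \eqref{eq:coideal},
\begin{equation}\label{eq:lower}
\tD\rho-1\otimes\rho\in\sY\otimes\cF_{\le n-1}
\end{equation}
whenever $\rho$ is, modulo $\cF_{\le n-1}$, a linear combination of products of $n$ factors $\sB(y)$.

Put $\fn=\fp z\oplus\fk z^2\oplus\fp z^3\oplus\cdots$ and $\fl=\fk\oplus\fn\subset\fg[z]$. As $\fg$ is simple, $[\fp,\fp]=\fk$ and $[\fk,\fp]=\fp$. Hence $\fn$ is the quotient of the free Lie algebra $\operatorname{Lie}(\fp)$ by a graded ideal $\fr$. The map $\gr\phi$ has image $\bU(\fl)$, and its kernel is generated by $\fr$. Choose a graded $\fk$-stable complement $\fe$ to $[\operatorname{Lie}(\fp),\fr]$ in $\fr$. It generates the ideal $\fr$, and $\fe\cong H_2(\fn)$ by Hopf's formula.

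\begin{Lemma}\label{lem:H2}
The $\fk$-module $\fe$ has no nonzero invariants.
\end{Lemma}
\begin{proof}
By \cite[Ch.~8]{Kac}, $\fn$ is the nilradical of a standard parabolic subalgebra of the affine Lie algebra attached to $\theta$. The Levi subalgebra is $\fk$ plus the center and the derivation. By \cite{GL}, $H_2(\fn)$ is a sum of irreducible Levi modules with extremal weights $\pm(w\hat\rho-\hat\rho)$, where $\hat\rho$ is the affine Weyl vector and $w$ has length $2$. If one of them were trivial over $\fk$, then $w\hat\rho-\hat\rho$ would be a multiple of the null root. The null root is isotropic and is not orthogonal to $\hat\rho$. Since $w\hat\rho$ and $\hat\rho$ have the same norm, we would get $w=1$.
\end{proof}

The next lemma is the PBW theorem for $\Ytw$. See \cite{BR}, and \cite[Th.~A]{Lu2} for a proof based on similar ideas. We include a short argument.

\begin{Lemma}\label{lem:PBW}
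We have $\gr\cI=\Ker\gr\phi$.
\end{Lemma}
\begin{proof}
Assume this in degrees less than $n$. Then $\mathcal C=\phi(\cF_{\le n-1})$ has $\gr\mathcal C=\bU(\fl)_{\le n-1}$. Let $\rho\in\fr$ have degree $n$, and view it as a Lie polynomial in the $\sB(y)$. Then $\phi(\rho)\in\sY_{\le n-1}$, and we must show $\phi(\rho)\in\mathcal C$.

Drinfeld's relations show that $x\mapsto-\theta x$, $J(x)\mapsto J(\theta x)$ defines an anti-involution $\psi$ of $\sY$. It is $-1$ on $\fk$ and on each $\sB(y)$. So it preserves $\mathcal C$ and negates $\phi(\rho)$. On $\fg[z]\subset\gr\sY$ it is $-1$ on $\fl$, and $+1$ on $\mathfrak m=\fp\oplus\fk z\oplus\fp z^2\oplus\cdots$.

Suppose $\phi(\rho)\notin\mathcal C$. Choose $f\in\phi(\rho)+\mathcal C$ of least degree. By averaging we may assume $\psi f=-f$. By minimality, its symbol $\bar f$ is not in $\bU(\fl)$. From \eqref{eq:lower} we get $\Delta f-1\otimes f\in\sY\otimes\mathcal C$, and therefore
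\[
\Delta\bar f-1\otimes\bar f\in\bU(\fg[z])\otimes\bU(\fl).
\]
Identify the coalgebra $\bU(\fg[z])$ with $\operatorname{Sym}(\fl\oplus\mathfrak m)$ by symmetrization. The inclusion says that the derivatives of $\bar f$ in the variables from $\mathfrak m$ are constants. Thus $\bar f\in\bU(\fl)\oplus\mathfrak m$. The equation $\psi\bar f=-\bar f$ kills the component in $\mathfrak m$, a contradiction.
\end{proof}

\begin{Proposition}\label{prop:crit}
Let $M$ be an $\cF$-module. Suppose that every $\rho\in\cF$ with $\tD\rho-1\otimes\rho\in\sY\otimes\operatorname{Ann}M$ commutes with $\fk$ on $M$. Then $\cI M=0$, so $M$ is a $\Ytw$-module.
\end{Proposition}
\begin{proof}
We show that $\cI_{\le n}$ kills $M$ by induction, starting from $\cI_{\le0}=0$. By Lemma~\ref{lem:PBW} and complete reducibility, the degree $n$ part of $\fe$ lifts to a $\fk$-submodule $\tilde\fe\subset\cI_{\le n}$. Moreover $\cI_{\le n}$ lies in the ideal generated by $\tilde\fe$ and $\cI_{\le n-1}$.

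For $\rho\in\tilde\fe$, the element $\tD\rho-1\otimes\rho$ is killed by $1\otimes\phi$. By \eqref{eq:lower} it lies in $\sY\otimes\cI_{\le n-1}$. The hypothesis now shows that $[\fk,\tilde\fe]$ kills $M$. But $[\fk,\tilde\fe]=\tilde\fe$ by Lemma~\ref{lem:H2}.
\end{proof}

\section{Involutions on quiver varieties}\label{sec:inv}

\subsection{Dimension vectors}
Let $\Lambda=\ZZ^I\oplus\ZZ^I$. An element $\gamma=(\bv,\bw)$ has weights $\lambda=\sum\bw_i\varpi_i$ and $\mu=\lambda-\sum\bv_i\alpha_i$. We also write $\alpha_i$ and $\varpi_i$ for the basis vectors of the first and the second summand of $\Lambda$. Put
\[
d(\gamma,\gamma')=(\lambda,\lambda')-(\mu,\mu')=\bv\cdot\bw'+\bw\cdot\bv'-\bv\cdot\mathbf C\bv'.
\]
The involution $\sigma(\lambda,\mu)=(\sigma'\lambda^\star,-\sigma'\mu)$ of $\Lambda$ preserves $d$. It permutes the coordinates of $\bw$, and $\sigma\alpha_i=-\alpha_{\sigma'i}$. Let $I_0$ be the set of vertices fixed by $\sigma'$. It follows that
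\begin{equation}\label{eq:minus}
\Lambda^-:=\Ker(1+\sigma)=(1-\sigma)\Lambda+\sum_{j\in I_0}\ZZ\alpha_j .
\end{equation}
For $\gamma\in\Lambda$ and $\delta\in\Lambda^-$ we have
\begin{equation}\label{eq:even}
d(\gamma-\sigma\gamma,\delta)=2d(\gamma,\delta).
\end{equation}

\subsection{$\sigma$-quiver varieties}
Let $\fM(\gamma)$ be the quiver variety, parametrizing stable triples $(B,a,b)$. It is connected when nonempty \cite{CB}. Its invertible functions are constant, as it is projective over a cone. For an $I$-graded space $W$, let $\fM(W)$ be the union over all $\bv$, and put $W^\sigma_i=W^*_{\sigma'(i^\star)}$. Let $\cU_i=\mathcal W_i-\sum_k a_{ik}\mathcal V_k$ be the usual combination of tautological bundles.

\begin{Fact}[{\cite{Li}, \cite[\S3, \S4(i)]{N}}]\label{fact:sigma}
There are $\CC^\times_\hbar$-equivariant symplectic isomorphisms $\sigma\colon\fM(W)\to\fM(W^\sigma)$ sending $\fM(\gamma)$ to $\fM(\sigma\gamma)$. They are functorial in $W$ and compatible with direct sums.

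\textup{(1)} A form of the chosen type identifies $W$ with $W^\sigma$ and makes $\sigma$ an involution. The fixed locus $\fM^\sigma(W)$ is smooth and symplectic. Its equivariant cohomology is free.

\textup{(2)} On the affine quotient, $\sigma$ is given up to signs by taking adjoints and applying $\sigma'\star$ to the quiver. In $K$-theory, equivariant for the isometry group of $W$, we have $\sigma^*\cU_i=-\cU_{\sigma'i}^\vee$.

\textup{(3)} Give $U\oplus U^\sigma$ the hyperbolic form, and let $\CC^\times$ act with weights $1,-1,0$ on $U,U^\sigma,W$. Its fixed locus in $\fM^\sigma(W\oplus U\oplus U^\sigma)$ is $\fM(U)\times\fM^\sigma(W)$, embedded by $(y,x)\mapsto y\oplus x\oplus\sigma y$.
\end{Fact}

\begin{Lemma}\label{lem:rank}
Let $Z$ be a component of $\fM^\sigma(W)$ with dimension vector $\beta$. In \textup{(3)}, the attracting part of the normal bundle of $\fM(\gamma)\times Z$ has rank $d(\gamma,\beta)+q(\gamma)$, where $q(\gamma)$ depends only on $\gamma$.
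\end{Lemma}
\begin{proof}
Scale $U,W,U^\sigma$ by independent variables $t_1,t_0,t_{-1}$. In the ambient quiver variety, the normal directions of weights $t_1/t_0$ and $t_0/t_{-1}$ both have rank $d(\gamma,\beta)$, and $\sigma$ exchanges them. They contribute $d(\gamma,\beta)$. The directions of weight $t_1/t_{-1}$ are tangent to $\fM(U\oplus U^\sigma)$. Their $\sigma$-fixed part is a vector bundle on the connected variety $\fM(\gamma)$, and we call its rank $q(\gamma)$.
\end{proof}

\subsection{A curve}
Let $j\in I_0$, let $U$ be a line at $j$, and let $W=U\oplus U^\sigma$. The varieties $\fM(\varpi_j)$ and $\fM(\varpi_j+\alpha_j)$ are points, say $y$ and $y'$. The $\sigma$-fixed points $x_0=y\oplus\sigma y$ and $x_\infty=y'\oplus\sigma y'$ have the same dimension vector.

\begin{Lemma}\label{lem:curve}
There is a $\sigma$-stable curve $C_j=\{x_t\mid t\in\mathbb P^1\}\subset\fM(W)$ through $x_0$ and $x_\infty$, on which $\det\cU_i$ has degree $a_{ij}$. We have $\sigma x_t=x_{\eta_jt}$ with $\eta_j=\pm1$. Changing the type changes the sign of $\eta_j$.
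\end{Lemma}
\begin{proof}
Let $\Pi$ be the preprojective algebra and $S_k$ its simple modules. The projective module $P$ with top $S_j$ is injective, with socle $S_{j^\star}$. The socle is spanned by a path $\mathsf p$ from $j$ to $j^\star$ of the top degree of $\Pi$. See \cite{BBK}.

Points with $a=0$ are submodules of the injective module with socle $W$. The varieties containing $\sigma y$ and $\sigma y'$ have extremal weights, so they are points. Thus $\sigma y=P$ and $\sigma y'=\operatorname{rad}P$. Let $C_j$ consist of the submodules strictly between $\operatorname{rad}P$ and $S_j\oplus P$. It is a $\mathbb P^1$ containing $x_0=P$ and $x_\infty=S_j\oplus\operatorname{rad}P$. On it $\det\mathcal V_j$ has degree $-1$, and the other $\mathcal V_k$ are trivial. This gives the degrees.

For finite $t$, the point $x_t$ is obtained from $x_0$ by taking for the $U$-component of $b$ the projection of $P$ to its top, multiplied by $t$. Let $f$ be the component $U\to U^\sigma$ of $b_{j^\star}B_{\mathsf p}a_j$. Along $\{a=0\}$, the Hamiltonian flow of $f$ changes only the $U$-component of $b$. It adds a multiple of the $U^\sigma$-component of $b_{j^\star}B_{\mathsf p}$, which on $P$ is the projection to the top. So $t\mapsto x_t$ is an integral curve of $f$, after rescaling $t$.

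By Fact~\ref{fact:sigma}(2), $\sigma^*f$ is, up to sign, the same function for another path from $j$ to $j^\star$ of the same length. In $\Pi$ that path is a multiple of $\mathsf p$. The moment map equation gives $\sigma^*f=\eta_jf$ for a constant $\eta_j$, modulo terms with at least two factors $a$. Such terms do not affect the flow along $\{a=0\}$. Since $\sigma$ is symplectic and fixes $x_0$, we obtain $\sigma x_t=x_{\eta_jt}$. As $\sigma^2=\id$, we have $\eta_j=\pm1$.

Changing the type composes $\sigma$ with an automorphism of $W$ that is $-1$ on one of the two lines and $1$ on the other. This automorphism sends $x_t$ to $x_{-t}$.
\end{proof}

The subdiagram $I_0$ is connected or empty. It contains an edge precisely for the pairs $(\fg,\sigma')$ occurring in \eqref{eq:table}.

\begin{Lemma}\label{lem:eta}
Suppose that $I_0$ contains an edge. Then $\eta_j=1$ for all $j\in I_0$ in the spinorial type, and $\eta_j=-1$ for all $j\in I_0$ in the other type.
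\end{Lemma}
\begin{proof}
First let $\sigma'=\id$, and take the type $(+)$. Then $\fM^\sigma(W)$ is a moduli space of $\mathrm{SO}$-instantons on an ALE space \cite[Th.~A.1]{N}. The point $y\oplus\sigma y$ is $\mathcal E\oplus\mathcal E^*$, where $\mathcal E$ is the unitary instanton given by $y$. Its Stiefel--Whitney class $w_2$ is $c_1(\mathcal E)$ modulo $2$. In the basis of the second integral cohomology given by the tautological bundles, $c_1(\mathcal E)$ has coordinates $\langle h_i,\mu\rangle$ \cite[\S9]{KN}. So the classes $w_2$ of $x_0$ and $x_\infty$ differ by $(a_{ij})_{i\in I}$, which is nonzero modulo $2$. Hence $C_j\not\subset\fM^\sigma(W)$, and $\eta_j=-1$. By Lemma~\ref{lem:curve}, $\eta_j=1$ in type $(-)$.

Now let $\sigma'\ne\id$, so $\fg$ is of type D or $\mathrm E_6$. Then $j^\star=j$, and the symmetry of the form on $W_j$ is prescribed by the same rule as for $\sigma'=\id$ \cite[\S3(vi)]{N}. Thus $\sigma$ is the involution just considered, composed with the diagram automorphism. Use a $\sigma'$-invariant orientation. (The quiver is a tree and $W$ sits at one vertex, so the choices of signs on arrows in comparing orientations are absorbed by the gauge group.) Then $\sigma'$ acts on $P$, trivially on the top and by a sign $s$ on the socle. The composition multiplies $f$, and hence $\eta_j$, by $s$. We must show that $s=-1$.

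For $k\in I_0$ consider the complex $P_k\to\bigoplus_{l\sim k}P_l\to P_k$. It is exact in the middle since $P$ is injective. Its kernel and cokernel are the parts at $k$ of the socle and the top. So the integers $t_k=\tr(\sigma'|P_k)$ satisfy
\[
\sum_{l\in I_0}a_{kl}t_l=(1+s)\delta_{jk}.
\]
The diagram $I_0$ is of type $\mathrm A_m$, with $m=n-2$ for $\mathrm D_n$ and $m=2$ for $\mathrm E_6$. Number it $1,\dots,m$, starting from the end vertex of the whole diagram. If $s=1$, then $t_1=2(m+1-j)/(m+1)$. For $\mathrm E_6$ this is not an integer. For $\mathrm D_n$ it lies strictly between $0$ and $2$, whereas $t_1$ is even because $\dim P_1=2$. Hence $s=-1$.
\end{proof}

\subsection{Connected components}
Connected components of all the $\fM^\sigma(W)$, taken up to isometries of framing spaces, form a commutative monoid under direct sum. Let $\cG$ be its group completion, and $[Z]\in\cG$ the class of a component $Z$. Dimension vectors give a homomorphism $\beta\colon\cG\to\Lambda$.

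For nonempty $\fM(\gamma)$, let $[\gamma]$ be the class of the component containing the points $y\oplus\sigma y$, $y\in\fM(\gamma)$. This is additive in $\gamma$. Such $\gamma$ generate $\Lambda$, so we get a homomorphism $\Lambda\to\cG$. Let $N$ be its kernel. From $[\sigma\gamma]=[\gamma]$ and $\beta[\gamma]=\gamma+\sigma\gamma$ we obtain
\[
(1-\sigma)\Lambda\subset N\subset\Lambda^-.
\]

\begin{Proposition}\label{prop:N}
In the spinorial cases $N=\Lambda^-$. In all other cases $d$ is even on $N\times N$.
\end{Proposition}
\begin{proof}
Note that $[\alpha_j]$ is the difference of the classes of $x_\infty$ and $x_0$. In a spinorial case $C_j$ is pointwise fixed, so $\alpha_j\in N$ for all $j\in I_0$. Then $N=\Lambda^-$ by \eqref{eq:minus}. If $I_0$ has no edge, $d$ is even on $\Lambda^-$ by \eqref{eq:minus} and \eqref{eq:even}. It remains to treat the case where all $\eta_j$ are $-1$.

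Fix $i\in I_0$ and put $\cL=\det\cU_i$. Let $\beta_1$ be a $\sigma$-fixed dimension vector. By Fact~\ref{fact:sigma}(2) there is an isomorphism $\sigma^*\cL\cong\cL$ on $\fM(\beta_1)$, equivariant under isometries. It is unique up to a scalar. At a $\sigma$-fixed point $x$ it is multiplication by a number $g(x)$, whose square does not depend on $x$. Hence $g(x)/g(x')$ is a sign. It depends only on the components of $x$ and $x'$ up to isometry.

This sign does not change if we add the same point $x''$ to $x$ and $x'$. Indeed, the restriction of $\cL$ to $\fM(\beta_1)\oplus x''$ is isomorphic to $\cL$, and uniqueness applies. We therefore get a homomorphism $\chi_i\colon\Ker\beta\to\{\pm1\}$.

On $C_j$ the involution is $t\mapsto-t$. Its lift to a line bundle of degree $a_{ij}$ acts at the two fixed points with ratio $(-1)^{a_{ij}}$. So $\chi_i[\alpha_j]=(-1)^{a_{ij}}$. By \eqref{eq:minus} and \eqref{eq:even},
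\[
\chi_i[\delta]=(-1)^{d(\alpha_i,\delta)}\qquad(\delta\in\Lambda^-).
\]
For $\delta\in N$ the left side is $1$ for every $i\in I_0$. Thus $d(\Lambda^-,N)\subset2\ZZ$.
\end{proof}

\section{Stable envelopes with coefficients}\label{sec:stab}

\subsection{Coefficients}\label{subsec:coeff}
Fix an orientation of the quiver, and put
\[
\ve(\gamma,\gamma')=(-1)^{\bv\cdot\bw'-\bv\cdot\bv'+\sum_{k\to l}\bv'_k\bv_l}.
\]
Let $\bA$ be the algebra with basis $e_\gamma$ ($\gamma\in\Lambda$) and product $e_\gamma e_{\gamma'}=\ve(\gamma,\gamma')e_{\gamma+\gamma'}$. Then
\[
e_\gamma e_{\gamma'}=(-1)^{d(\gamma,\gamma')}e_{\gamma'}e_\gamma .
\]
Let $\bA_N$ be the span of the $e_\delta$ with $\delta\in N$. We take for $S$ an irreducible $\bA_N$-module. If $\bA_N$ is commutative, we let the $e_\delta$ for a basis of $N$ act by $1$, so that every $e_\delta$ acts by a sign.

We have $\dim S=2^{r/2}$, where $r$ is the rank of $d$ modulo $2$ on $N$. By Proposition~\ref{prop:N}, $r=0$ outside the spinorial cases. In the spinorial cases, \eqref{eq:minus} and \eqref{eq:even} show that $r$ is the rank modulo $2$ of $(a_{ij})_{i,j\in I_0}$. This gives \eqref{eq:table}.

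Fix a $\sigma$-invariant $\beta_0\in\Lambda$. From now on we consider only dimension vectors in $\beta_0+(1+\sigma)\Lambda$. This coset is stable under adding hyperbolic summands. It contains all $\sigma$-invariant vectors with a given $\bw$ as soon as it contains one, because two of them differ by $(\bv,0)$ with $\sigma'\bv=-\bv$. So there is no loss of generality.

Let $\mathcal Z\subset\cG$ be the inverse image of the coset. The group $\Lambda$ acts on $\mathcal Z$ by adding $[\gamma]$, with stabilizer $N$. In each orbit choose a point $\zeta_0$ with $\beta(\zeta_0)=\beta_0$. Take a copy of $\bA\otimes_{\bA_N}S$ for this orbit, and put $E_{\zeta_0+[\gamma]}=e_\gamma\otimes S$. We obtain spaces $E_\zeta\cong S$ for $\zeta\in\mathcal Z$, and isomorphisms $e_\gamma\colon E_\zeta\to E_{\zeta+[\gamma]}$.

\begin{Lemma}\label{lem:scalar}
There are scalars $c(\gamma)\ne0$ such that $e_{\sigma\gamma}^{-1}e_\gamma$ acts on every $E_\zeta$ by $(-1)^{d(\gamma,\beta(\zeta))}c(\gamma)$.
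\end{Lemma}
\begin{proof}
The element is $\pm e_{\gamma-\sigma\gamma}$. It is central in $\bA_N$ by \eqref{eq:even}, so it acts on $S$ by a scalar. It commutes with $e_\delta$ up to the sign $(-1)^{d(\gamma,\delta+\sigma\delta)}$. Finally, $\delta+\sigma\delta=\beta(\zeta)-\beta_0$ for $\zeta=\zeta_0+[\delta]$.
\end{proof}

We define
\[
\cH(W)=\bigoplus_Z H^*_\TT(Z)\otimes E_{[Z]}\ \cong\ H^*_\TT(\fM^\sigma(W))\otimes S,
\]
where $Z$ runs over the components of $\fM^\sigma(W)$.

\subsection{Stable envelopes}
Let $X$ be a quiver variety or a $\sigma$-quiver variety. Let $A$ be a torus acting on $X$ through the framing, and $\mathfrak C$ a chamber. We write $\Stab^\circ_{\mathfrak C}$ for the stable envelope whose restriction to each fixed component is exactly the Euler class $e(N^-)$ of the repelling normal bundle.

\begin{Fact}[{\cite[\S3]{MO}, \cite[\S4(iv),(v)]{N}}]\label{fact:stab}
\textup{(1)} The restriction of $\Stab^\circ_{\mathfrak C}$ to $X^A$ is triangular. Its off-diagonal restrictions to a component are divisible by $\hbar$, and have $A$-degree less than half the codimension of that component. The map $\Stab^\circ_{\mathfrak C}$ preserves cohomological degree minus complex dimension.

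\textup{(2)} For a face $\mathfrak C'$ of $\mathfrak C$ we have $\Stab^\circ_{\mathfrak C}=\Stab^\circ_{\mathfrak C'}\circ\Stab^\circ_{\mathfrak C/\mathfrak C'}$.
\end{Fact}

Part (2) is \cite[Lemma~3.6.1]{MO}. It needs no hypothesis on signs, since $e(N^-)$ is the product of the corresponding classes for $\mathfrak C'$ and $\mathfrak C/\mathfrak C'$.

Let $U_1,U_2$ be lines at arbitrary vertices, with equivariant parameters $u_1,u_2$. Put $U_{-a}=U_a^\sigma$, $u_{-a}=-u_a$ and $F_a=H^*_{\CC^\times_\hbar}(\fM(U_a))$. The space $F_a$ depends only on the vertex of $U_a$. Subscripts $a,b$ will denote lines, and $i$ will denote vertices.

On $\fM(U_a\oplus U_b)$, the stable envelope for $u_a>u_b$ with the standard polarization $T^{1/2}$ of \cite[\S4(iii)]{N} is $\ve(\gamma_a,\gamma_b)\Stab^\circ$ on $\fM(\gamma_a)\times\fM(\gamma_b)$. Indeed, the exponent in $\ve(\gamma_a,\gamma_b)$ is the rank of the attracting part of $T^{1/2}$. Let $R_{ab}(u_a-u_b)\in\End(F_a\otimes F_b)$ be the $R$-matrix for this polarization, from $u_a>u_b$ to $u_b>u_a$.

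\begin{Fact}[{\cite{Va}, \cite[Th.~4.9(1)]{N}, \cite[Th.~3]{Dr}}]\label{fact:R}
The Yangian acts on $F_i$, and the cohomology of $\fM(\gamma)$ is the weight space of weight $\mu$. The action of $\fg$ preserves degree minus dimension. Up to a scalar series, $R_{ab}$ is the evaluation of the universal $R$-matrix. Thus, modulo scalars,
\begin{equation}\label{eq:logR}
\ln R_{ab}(u)=\frac{\hbar\,\Omega}u+\frac\hbar{u^2}\sum_r\bigl(x_r\otimes J(x_r)-J(x_r)\otimes x_r\bigr)+O(u^{-3}).
\end{equation}
\end{Fact}

The signs of $\hbar$ and $J$ are matters of convention, and we fix them by \eqref{eq:logR}.

Let $\Stab^\circ_a$ be the stable envelope of $\fM^\sigma(W\oplus U_a\oplus U_{-a})$ for the chamber $u_a>0$, with fixed locus written as $\fM(U_a)\times\fM^\sigma(W)$. We define the \emph{twisted stable envelope} by
\begin{equation}\label{eq:def}
\begin{gathered}
\Stab_a\colon F_a[u_a]\otimes\cH(W)\to\cH(W\oplus U_a\oplus U_{-a}),\\
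\xi\otimes m\otimes s\longmapsto\Stab^\circ_a(\xi\otimes m)\otimes e_\gamma s
\qquad\text{for }\xi\in H^*_{\CC^\times_\hbar}(\fM(\gamma)).
\end{gathered}
\end{equation}
This makes sense because the component containing $\fM(\gamma)\times Z$ has class $[Z]+[\gamma]$. The map is injective, and invertible after localization.

Put $\Stab_{a,b}=\Stab_a\circ(1\otimes\Stab_b)$. We suppress permutations of tensor factors.

\begin{Lemma}\label{lem:wall}
We have $\Stab_{b,a}^{-1}\Stab_{a,b}=R_{ab}(u_a-u_b)\otimes\id_{\cH(W)}$.
\end{Lemma}
\begin{proof}
Apply Fact~\ref{fact:stab}(2) to the face $u_a>u_b=0$. It shows that $\Stab_{a,b}$ is $\Stab^\circ_{u_a>u_b>0}\otimes e_{\gamma_a}e_{\gamma_b}$. Now apply it to the face $u_a=u_b>0$, whose fixed locus is $\fM(U_a\oplus U_b)\times\fM^\sigma(W)$. We obtain
\[
\Stab_{a,b}=\bigl(\Stab^\circ_{u_a=u_b>0}\otimes e_{\gamma_a+\gamma_b}\bigr)\circ\bigl(\ve(\gamma_a,\gamma_b)\Stab^\circ_{u_a>u_b}\otimes\id\bigr).
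\]
The first factor is symmetric in $a,b$. The second is the polarized stable envelope of $\fM(U_a\oplus U_b)$.
\end{proof}

\subsection{$K$-matrix}
We define
\[
K_a(u_a)=\Stab_{-a}^{-1}\Stab_a\colon F_a[u_a]\otimes\cH(W)\dashrightarrow F_{-a}[-u_a]\otimes\cH(W).
\]
It satisfies $K_{-a}(-u)K_a(u)=\id$. By Fact~\ref{fact:stab}(1), it expands in powers of $u^{-1}$ with non-localized coefficients.

\begin{Proposition}\label{prop:K}
\textup{(1)} There is an isomorphism $\kappa_a\colon F_a\to F_{-a}$, independent of $W$, such that $K_a(\infty)=\kappa_a\otimes\id$. Moreover $K_a(u)\equiv\kappa_a\otimes\id$ modulo $\hbar$.

\textup{(2)} Let $K'_a$ be the $K$-matrix for $W'=W\oplus U_b\oplus U_{-b}$. Then
\[
K'_a(u_a)\,(1\otimes\Stab_b)=(1\otimes\Stab_b)\,R_{b,-a}(u_a+u_b)\,K_a(u_a)\,R_{ab}(u_a-u_b).
\]

\textup{(3)} The reflection equation holds:
\begin{multline*}
K_b(u_b)R_{b,-a}(u_a+u_b)K_a(u_a)R_{ab}(u_a-u_b)\\
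=R_{-b,-a}(u_a-u_b)K_a(u_a)R_{a,-b}(u_a+u_b)K_b(u_b).
\end{multline*}
\end{Proposition}
\begin{proof}
(1) Both at $u=\infty$ and modulo $\hbar$, only the diagonal restrictions contribute. On $\fM(\gamma)\times Z$, the ratio of the two Euler classes becomes $(-1)^{d(\gamma,\beta[Z])+q(\gamma)}$ by Lemma~\ref{lem:rank}. The coefficients contribute $e_{\sigma\gamma}^{-1}e_\gamma$. By Lemma~\ref{lem:scalar} the dependence on $Z$ cancels. So $\kappa_a=(-1)^{q(\gamma)}c(\gamma)\sigma_*$ on the cohomology of $\fM(\gamma)$.

(2) The left side is $(1\otimes\Stab_b)\Stab_{-a,b}^{-1}\Stab_{a,b}$. Pass through the sequence $(a,b)$, $(b,a)$, $(b,-a)$, $(-a,b)$, and use Lemma~\ref{lem:wall} for the first and the last step.

(3) Both sides equal $\Stab_{-a,-b}^{-1}\Stab_{a,b}$. For the left side, continue the sequence in (2) by one step. For the right side use $(a,b)$, $(a,-b)$, $(-b,a)$, $(-b,-a)$, $(-a,-b)$.
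\end{proof}

\subsection{The involution on $\fg$}
Put $V=\bigoplus_{i\in I}F_i$. The maps $\kappa_a$ form an automorphism $\kappa$ of $V$, and $\kappa^2=\id$.

\begin{Lemma}\label{lem:theta}
There is an involution $\theta$ of $\fg$ with $\kappa^{-1}x\kappa=\theta x$ on $V$. After rescaling the Chevalley generators, $\theta x_i^\pm=-x^\mp_{\sigma'i}$. After replacing $J$ by $J_{c}$ for a suitable $c\in\Bbbk$, we also have $\kappa^{-1}J(x)\kappa=-J(\theta x)$.
\end{Lemma}
\begin{proof}
Let $u_a,u_b\to\infty$ in the reflection equation, keeping $u=u_a-u_b$ fixed. This gives
\[
(\kappa\otimes\kappa)^{-1}R_{-b,-a}(u)(\kappa\otimes\kappa)=R_{ab}(u).
\]
Compare the expansions \eqref{eq:logR}. The displayed terms there are traceless, so the scalars can be ignored.

At order $u^{-1}$ we find that $\kappa\otimes\kappa$ fixes $\Omega\in\End(V\otimes V)$. Hence conjugation by $\kappa$ preserves $\Bbbk\otimes\fg$, and defines an involution $\theta$. Since $\kappa$ sends the weight $\mu$ to $-\sigma'\mu$, we have $\theta x_i^+=c_ix^-_{\sigma'i}$ with $c_i\in\CC^\times$. As $\theta^2=\id$, we have $c_i=c_{\sigma'i}$. So a rescaling makes every $c_i$ equal to $-1$.

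Put $D(x)=\kappa^{-1}J(\theta x)\kappa+J(x)$. At order $u^{-2}$ we find
\[
\sum_r D(x_r)\otimes x_r=\sum_r x_r\otimes D(x_r).
\]
Hence $D(\fg)\subset\Bbbk\otimes\fg$. The map $D$ is $\fg$-equivariant, so it is a scalar, say $-2c$. Replacing $J$ by $J_c$ makes it zero, and does not affect \eqref{eq:logR}.
\end{proof}

We use this $\theta$ and this $J$ to define $\Ytw$. A different choice of $\beta_0$ or $S$ changes $\Ytw$ at most by a Hopf algebra automorphism of $\sY$.

\section{Representations on cohomology of $\sigma$-quiver varieties}\label{sec:action}

\subsection{Generators}
Let $L(u)=\kappa^{-1}K(u)$, acting on $V\otimes\cH(W)$ by $\kappa_a^{-1}K_a(u)$ on each summand. By Proposition~\ref{prop:K}(1) we can write
\[
\ln L(u)=\hbar\bigl(L_1u^{-1}+L_2u^{-2}+\cdots\bigr),\qquad L_r\in\End(V)\otimes\End\cH(W).
\]
Let $\tr$ be the trace over $V$, and define $\nu>0$ by $\tr(xy)=\nu(x,y)$ for $x,y\in\fg$. The $\fg$-module $V$ is self-dual, since $F_i^*\cong F_{i^\star}$ \cite[Prop.~5.1]{N}. Therefore
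\begin{equation}\label{eq:cubic}
\tr(xyy')=\tfrac\nu2(x,[y,y'])\qquad(x,y,y'\in\fg).
\end{equation}
We define operators on $\cH(W)$ by
\begin{equation}\label{eq:gen}
\widehat x=\frac1{2\nu}\tr(xL_1)\quad(x\in\fk),\qquad
\widehat\sB(y)=\frac1{2\nu}\tr(yL_2)\quad(y\in\fp).
\end{equation}

\begin{Lemma}\label{lem:coproduct}
Under $\Stab_b\colon F_b[u_b]\otimes\cH(W)\to\cH(W')$, the operators $\widehat x$ and $\widehat\sB(y)$ on $\cH(W')$ correspond to
\[
x\otimes1+1\otimes\widehat x,\qquad
\sB(y)\otimes1+1\otimes\widehat\sB(y)+\hbar\sum_r[y,k_r]\otimes\widehat{k_r}.
\]
\end{Lemma}
\begin{proof}
Put $u=u_a$, $v=u_b$, and work on $V\otimes F_b[v]\otimes\cH(W)$. By Proposition~\ref{prop:K}(2), the matrix $L'(u)$ for $W'$ corresponds to
\[
\bigl(\kappa^{-1}R_{b,-a}(u+v)\kappa\bigr)\,L(u)\,R_{ab}(u-v).
\]
We ignore terms that are scalar on each $F_a\otimes F_b$, as the traces in \eqref{eq:gen} kill them. By \eqref{eq:logR} and Lemma~\ref{lem:theta}, modulo $u^{-3}$,
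\begin{align*}
\ln R_{ab}(u-v)&=\frac{\hbar(\Omega_\fk+\Omega_\fp)}u+\frac\hbar{u^2}\sum_r\bigl(x_r\otimes J_v(x_r)-J(x_r)\otimes x_r\bigr),\\
\ln\kappa^{-1}R_{b,-a}(u+v)\kappa&=\frac{\hbar(\Omega_\fk-\Omega_\fp)}u-\frac\hbar{u^2}\sum_r\bigl(\theta x_r\otimes J_v(x_r)+J(\theta x_r)\otimes x_r\bigr).
\end{align*}
The Campbell--Hausdorff formula gives $L_1'=L_1+2\Omega_\fk$ and
\[
L_2'=L_2+2\sum_sp_s\otimes J_v(p_s)-2\sum_rJ(k_r)\otimes k_r+\hbar[\Omega_\fk,\Omega_\fp]-\hbar[\Omega_\fp,L_1].
\]
The first equation proves the claim for $\widehat x$.

Apply $\frac1{2\nu}\tr(y\,\cdot\,)$ to the five terms of $L'_2$. The first two give $1\otimes\widehat\sB(y)$ and $J_v(y)\otimes1$. The third gives $0$, because $\tr(yJ(x))$ is an invariant bilinear form on $\fg$ and $\fp\perp\fk$. By \eqref{eq:cubic}, the fourth gives
\[
\frac\hbar4\sum_{r,s}(y,[k_r,p_s])(k_rp_s+p_sk_r)\otimes1=\frac\hbar4[y,C_\fk]\otimes1 .
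\]
Since $\tr(y[p_s,L_1])=\tr([y,p_s]L_1)$, the fifth gives
\[
-\hbar\sum_sp_s\otimes\widehat{[y,p_s]}=\hbar\sum_r[y,k_r]\otimes\widehat{k_r}.
\]
The sum is the asserted operator.
\end{proof}

\subsection{Relations}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:coproduct} applies to both $\Stab_a$ and $\Stab_{-a}$, which have the same target. So $K_a(u)$ intertwines the operators in that lemma on $F_a[u]\otimes\cH(W)$ with those on $F_{-a}[-u]\otimes\cH(W)$.

For $x\in\fk$ the map $\kappa$ commutes with $x$. Hence $x\otimes1+1\otimes\widehat x$ commutes with $L(u)$, and with every $L_r$. Taking traces gives
\[
[\widehat x,\tr(x'L_r)]=\tr([x,x']L_r)\qquad(x'\in\fg).
\]
Thus \eqref{eq:gen} defines an $\cF$-module structure on $\cH(W)$. By Lemma~\ref{lem:coproduct}, the stable envelopes and $K$-matrices are $\cF$-linear, where $\cF$ acts on tensor products through $\tD$.

Suppose that $\tD\rho-1\otimes\rho\in\sY\otimes\operatorname{Ann}\cH(W)$. Then $\rho$ acts as $1\otimes\rho$ on both the source and the target of each $K_a(u)$. So $1\otimes\rho$ commutes with $L(u)$, and therefore $\rho$ commutes with all $\widehat x$. By Proposition~\ref{prop:crit}, $\cI$ kills $\cH(W)\otimes\CC(\hbar)$. Since $\cH(W)$ is free over $\Bbbk$, it is a module over $\cF/\cI=\Ytw$. This proves (1). Part (2) is Lemma~\ref{lem:coproduct} together with Proposition~\ref{prop:K}(3).
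\end{proof}

\section{Polarizations}\label{sec:pol}

\subsection{The compatibility condition}
Let $W=W^0\oplus W^1\oplus W^{-1}\oplus W^2\oplus W^{-2}$ with $W^{-a}=(W^a)^\sigma$, all of arbitrary dimension. Let $A$ be the torus with coordinates $u_1,u_2$ that scales $W^{\pm1}$ and $W^{\pm2}$. The fixed components in $X=\fM^\sigma(W)$ are $\fM(\gamma_1)\times\fM(\gamma_2)\times Z$.

Given a chamber $\mathfrak C$, a polarization is $s_{\mathfrak C}\,e(N^-)|_A$ for a function $s_{\mathfrak C}(\gamma_1,\gamma_2,Z)=\pm1$. Crossing the wall $u_1=u_2$ multiplies $s_{\mathfrak C}$ by $(-1)^{d(\gamma_1,\gamma_2)}$. Crossing $u_2=0$ multiplies it by $(-1)^{d(\gamma_2,\beta[Z])+q(\gamma_2)}$, by Lemma~\ref{lem:rank}.

In these terms, \cite[Assumption~5.4]{N} requires the following for each of the four walls. For one, and then every, adjacent chamber, we have $s_{\mathfrak C}=s's''$, where
\begin{itemize}
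\item $s''$ depends only on the component of the fixed locus of the wall;
\item $s'$ is independent of $Z$ for the walls $u_1=\pm u_2$, of $\gamma_1$ for $u_2=0$, and of $\gamma_2$ for $u_1=0$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:pol}(1)]
Suppose that we are not in a spinorial case. Each $E_\zeta$ is a line, with a basis vector of the form $e_\delta\otimes1$. In these bases $e_\gamma\colon E_\zeta\to E_{\zeta+[\gamma]}$ is a sign $s(\gamma,\zeta)$, and $c(\gamma)=\pm1$. Put $\zeta=[Z]$. For the chamber $u_1>u_2>0$ define
\[
s_{\mathfrak C}=s(\gamma_2,\zeta)\,s(\gamma_1,\zeta+[\gamma_2])=\ve(\gamma_1,\gamma_2)\,s(\gamma_1+\gamma_2,\zeta).
\]
These are the required factorizations for $u_2=0$ and for $u_1=u_2$.

In the chamber $u_2>u_1>0$ the sign becomes
\[
\ve(\gamma_2,\gamma_1)\,s(\gamma_1+\gamma_2,\zeta)=s(\gamma_1,\zeta)\,s(\gamma_2,\zeta+[\gamma_1]),
\]
as required for $u_1=0$. In the chamber $u_1>-u_2>0$, Lemma~\ref{lem:scalar} shows that it becomes
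\[
(-1)^{q(\gamma_2)}c(\gamma_2)\,\ve(\gamma_1,\sigma\gamma_2)\cdot s(\gamma_1+\sigma\gamma_2,\zeta),
\]
as required for $u_1=-u_2$.

Now take a spinorial case, and adjacent vertices $i,j\in I_0$. Let $W^0=0$, and let $W^1$, $W^2$ be lines at $i$, $j$. Consider the four fixed points with $\gamma_1\in\{\varpi_i,\varpi_i+\alpha_i\}$ and $\gamma_2\in\{\varpi_j,\varpi_j+\alpha_j\}$. By Lemma~\ref{lem:eta}, the two choices of $\gamma_2$ lie in one component of $\fM^\sigma(W^2\oplus W^{-2})$, and likewise for $\gamma_1$.

Let $\mathfrak C=\{u_1>u_2>0\}$. The condition at $u_2=0$ says that on these four points $s_{\mathfrak C}$ is a function of $\gamma_1$ times a function of $\gamma_2$. The condition at $u_1=0$ says the same about $(-1)^{d(\gamma_1,\gamma_2)}s_{\mathfrak C}$. Then $d(\alpha_i,\alpha_j)$ would be even. But it equals $1$.
\end{proof}

\subsection{The spin representation}
\begin{proof}[Proof of Theorem~\ref{thm:pol}(2)]
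Take $\beta_0=0$ and the base point $\zeta_0=0$, so that $\cH(0)=\Bbbk\otimes S$. By \eqref{eq:def} and Lemma~\ref{lem:scalar}, the block of $L(u)$ from $\fM(\gamma)$ to $\fM(\gamma')$ acts on $S$ through a multiple of $e_{\gamma-\gamma'}$. Put $X_j=x_j^+-x_j^-$ for $j\in I_0$. Only the blocks with $\gamma-\gamma'=\pm\alpha_j$ contribute to $\widehat X_j$, and $e_{2\alpha_j}$ is a scalar on $S$. So $\widehat X_j$ is a multiple of $e_{\alpha_j}$.

For adjacent $i,j\in I_0$, the operators $\widehat X_i$ and $\widehat X_j$ therefore anticommute. The relation $[X_i,[X_i,X_j]]=-X_j$ becomes $4\widehat X_i^2\widehat X_j=-\widehat X_j$. It remains to show that no $\widehat X_i$ vanishes.

Suppose that $\widehat X_i=0$ on $S$, and choose an adjacent $j\in I_0$. Let $W=U\oplus U^\sigma$ as in Lemma~\ref{lem:curve}. By Theorem~\ref{thm:main}(2), the operator $g=\exp(\pi\widehat X_i)$ on $\cH(W)$ is a polynomial in $\widehat X_i$. It corresponds to $(-1)^{\langle h_i,\mu\rangle}\otimes1$ on $F_j[u]\otimes S$. Modulo $\hbar$ the stable envelope is diagonal, and invertible after inverting $u$. So modulo $\hbar$, the operator $g$ multiplies the restriction of a class to $x_0$ by $1$, and its restriction to $x_\infty$ by $-1$.

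On the other hand, $x_0$ and $x_\infty$ lie in one component $Z$. By Facts~\ref{fact:stab}(1) and \ref{fact:R}, $g$ preserves degree minus dimension. For $0\ne s\in E_{[Z]}$, the part of $g(1_Z\otimes s)$ on $Z$ thus has degree $0$. It has the same restriction to both points, a contradiction.
\end{proof}

\section{Example -- symplectic instantons}\label{sec:ex}

Take type $\mathrm A_{\ell-1}$ with $\ell\ge3$, $\sigma'=\id$ and type $(-)$. Then $\fk=\so_\ell$. At $\hbar=1$ the algebra $\Ytw$ is the special twisted Yangian \cite{LWZ,Lu1}. Olshanski's $\mathrm Y(\mathfrak o_\ell)$ is the tensor product of this algebra and its own center \cite[\S2.9]{Mol}. Theorem~\ref{thm:main} therefore gives the symplectic counterpart of \cite[Th.~6.21]{N}: the equivariant cohomology of the moduli spaces of $\mathrm{Sp}$-instantons, tensored with $S$, is a representation of $\mathrm Y(\mathfrak o_\ell)$. The framing is arbitrary.

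Let $W=0$, and let $U$ be a line at the vertex $1$. Then $\fM(U)$ consists of $\ell$ points, with dimension vectors $\gamma_1,\dots,\gamma_\ell$, and $\fM^\sigma(U\oplus U^\sigma)$ is the ALE space $X$. By \cite[\S6(iii)]{N}, the untwisted $K$-matrix has entries $\delta_{st}-\hbar/(2u+\ell\hbar/2)$, up to an overall sign. In $L(u)$ the $(s,t)$ entry acquires the factor $e_{\gamma_s}^{-1}e_{\gamma_t}$.

Since $d(\gamma_s,\gamma_t)=1$ for $s\ne t$, the $e_{\gamma_s}$ anticommute. The ratios of their squares are scalars on $S$. After rescaling the basis of $F_1=\Bbbk^\ell$, we obtain
\[
L(u)=\id-\frac{\hbar}{2u+\ell\hbar/2}\sum_{s,t=1}^\ell E_{st}\otimes\psi_s\psi_t,
\qquad\psi_s\psi_t+\psi_t\psi_s=2\delta_{st},
\]
where $E_{st}$ are the matrix units. Thus $S$ is the spin representation of $\so_\ell$ for odd $\ell$, and a half-spin representation for even $\ell$. Up to a scalar factor and a shift of $u$, this $L(u)$ is the evaluation representation of $\mathrm Y(\mathfrak o_\ell)$ on $S$.

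Nakajima observed that the second cohomology of $X$ has dimension $\ell-1$, which is an obstruction to an action of $\so_\ell$. The factor $S$ removes it. By Theorem~\ref{thm:main}(2) and the semisimplicity of $\so_\ell$, we have $H^*(X)\otimes S\cong\CC^\ell\otimes S$ as $\so_\ell$-modules. The right side has two irreducible summands, of dimensions $\dim S$ and $(\ell-1)\dim S$. They are $H^0(X)\otimes S$ and $H^2(X)\otimes S$.

\end{document}
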